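\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\Prob}{\mathbb P}
\newcommand{\D}{\mathrm d}\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}\newcommand{\A}{\mathcal A}
\newcommand{\pp}{\mathfrak p}\newcommand{\mm}{\mathfrak m}
\newcommand{\MM}{\mathfrak M}\newcommand{\WW}{\mathscr W}

\title{Non-intersecting Brownian Motions:\\ Law of the Space-time Maximum and Freezing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limit law of the maximum, over space and time, of the log-characteristic polynomial of the stationary unitary Brownian motion, and of the circular Dyson Brownian motion at every inverse temperature $\beta>1$. For the real part and for the imaginary part, the maximum minus $\beta^{-1/2}(2\log N-\frac34\log\log N)$ converges to a Gumbel variable shifted by the logarithm of a critical Liouville quantum gravity mass. We also prove freezing: supercritical powers of the characteristic polynomial converge to a purely atomic measure.

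These results settle the dynamical form of the Fyodorov--Hiary--Keating predictions for this process. They refine the leading order of the maximum found in \cite{BF,Kel} to a limit law, and they complement the subcritical chaos limits of those works. The proof uses no determinantal structure. It shows that, down to the scale of a single gap, the field is a Gaussian free field corrected by an almost local function of the driving noise.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

The logarithm of the characteristic polynomial of a large unitary matrix resembles a Gaussian field with logarithmic covariance. Fyodorov, Hiary and Keating \cite{FHK} predicted that the resemblance reaches the largest values of the field. The maximum should converge in law after a centering with a universal $\log\log N$ term, and the associated Gibbs measures should freeze beyond a critical exponent. For one Haar unitary matrix the first two orders of the maximum were obtained in \cite{ABB,PZ18}. For one circular $\beta$-ensemble, tightness was proved in \cite{CMN} and convergence in law in \cite{PZ25}. The last two works rest on the Szeg\H o recursion, which describes the ensemble at a single time. See \cite{CMNN,LNPZ} for recent work on Fisher--Hartwig asymptotics and critical chaos in this static model.

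When the eigenvalues follow Dyson's dynamics, the field becomes two-dimensional and its limit is the Gaussian free field \cite{Spo}. Bourgade and Falconet \cite{BF} proved multi-time Fisher--Hartwig asymptotics for the unitary Brownian motion, and deduced that subcritical powers of the characteristic polynomial converge to the Liouville quantum gravity measure. Keles \cite{Kel} did the same for the Hermitian Ornstein--Uhlenbeck process. Both works locate the space-time maximum at $(\sqrt2+o(1))\log N$, and both use the determinantal structure at $\beta=2$. Two-dimensional chaos also arises from non-Hermitian matrices \cite{CiL,CFG}.

For log-correlated Gaussian fields much more is known: the maximum converges in law \cite{BDZ,Mad,DRZ}, and supercritical chaos is atomic \cite{MRV,BL}. To our knowledge, even the second order of the space-time maximum was unknown for Dyson's dynamics. The difficulty is that the constant order of the maximum is decided by a few neighboring particles, at a location where the field is exceptionally large. Gaussian approximations on mesoscopic scales do not see this.

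This article determines the law of the maximum (Theorem \ref{thm:max}) and proves freezing (Theorem \ref{thm:freeze}) for the dynamics on the circle.

\subsection{Main results}

Fix $\beta>1$ and let $\theta_1,\dots,\theta_N$ be the stationary solution on $\R/2\pi\Z$ of
\begin{equation}\label{eq:DBM}
\D\theta_k(\tau)=\sqrt{\frac4{\beta N}}\,\D B_k(\tau)+\frac1N\sum_{j\ne k}\cot\frac{\theta_k-\theta_j}{2}\,\D\tau .
\end{equation}
This equation has strong solutions without collisions \cite{CL}, and it is reversible for the circular $\beta$-ensemble. For $\beta=2$ the particles are Brownian motions conditioned never to meet, or equivalently the eigenangles of the unitary Brownian motion. Let $\pp$ stand for either $\Re$ or $\Im$. For $z=(\theta,\tau)$ on the cylinder $(\R/2\pi\Z)\times\R$ and off the trajectories, define
\[
\Psi_N(z)=\sqrt\beta\;\pp\sum_{k=1}^N\log\big(1-e^{\ii(\theta-\theta_k(\tau))}\big),\qquad m_N=2\log N-\tfrac34\log\log N ,
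\]
with the principal branch of the logarithm.

Let $h$ be the centered Gaussian field on the cylinder with covariance $-\log|1-e^{-|\tau-\tau'|+\ii(\theta-\theta')}|$. Fix a smooth radial probability density $\chi$ supported in the unit disc, and put $\chi_\varepsilon=\varepsilon^{-2}\chi(\cdot/\varepsilon)$. The critical chaos of $h$ is the limit in probability
\[
\mu(\D z)=\lim_{\varepsilon\to0}\sqrt{\log(1/\varepsilon)}\;\varepsilon^2e^{2(h*\chi_\varepsilon)(z)}\,\D z ,
\]
see \cite{DRSV,JSW,Lac}. We call a set \emph{regular} if it is compact, has nonempty interior and has a Lebesgue-null boundary.

\begin{theorem}\label{thm:max}
There is a constant $C_\infty\in(0,\infty)$, depending only on $\beta$ and $\pp$, such that for every regular set $\A$ and every continuous $f:\A\to\R$,
\[
\lim_{N\to\infty}\Prob\Big(\sup_{\A}(\Psi_N+f)\le m_N\Big)=\E\exp\Big(-C_\infty\int_\A e^{2f}\,\D\mu\Big).
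\]
In particular, $\sup_\A\Psi_N-m_N$ converges in distribution to $\frac12\mathsf G+\frac12\log(C_\infty\mu(\A))$, where $\mathsf G$ is a standard Gumbel variable independent of $h$.
\end{theorem}

\begin{remark}
For the unitary Brownian motion the centering of $\max\log|\det|$ is $\sqrt2(\log N-\frac38\log\log N)$. Taking $f$ constant on each of several disjoint sets gives the joint law of the maxima over these sets. In the limit they are the maxima of a Poisson process with intensity $2C_\infty\mu(\D z)e^{-2y}\D y$, conditionally on $h$.
\end{remark}

The imaginary part counts particles, so the theorem identifies the law of the largest displacement along the dynamics. Lift the angles to continuous real functions with $\theta_1<\dots<\theta_N<\theta_1+2\pi$. Let $\bar\theta_k(\tau)=\frac1N\sum_j\theta_j(\tau)+\frac{2\pi}N(k-\frac{N+1}2)$ be the equally spaced configuration with the same center.

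\begin{cor}\label{cor:rig}
For $T>0$ and $\A=(\R/2\pi\Z)\times[0,T]$, with $C_\infty$ the constant for $\pp=\Im$,
\[
\max_{k\le N,\ \tau\in[0,T]}N\big(\theta_k(\tau)-\bar\theta_k(\tau)\big)-\frac{2m_N}{\sqrt\beta}\ \xrightarrow[N\to\infty]{d}\ \frac{\mathsf G+\log(C_\infty\mu(\A))}{\sqrt\beta}-\pi .
\]
\end{cor}

The second theorem concerns the measures $e^{\gamma\Psi_N}\D z$ with $\gamma>2$. At $\beta=2$ these are the powers of the characteristic polynomial larger than $2\sqrt2$, which lie beyond the range of \cite{BF,Kel}.

\begin{theorem}\label{thm:freeze}
Let $\gamma>2$. There is a constant $C_\gamma\in(0,\infty)$, depending only on $\beta,\pp,\gamma$, such that on every regular set $\A$,
\[
N^2e^{\gamma(\Psi_N(z)-m_N)}\,\D z\ \xrightarrow[N\to\infty]{}\ \sum_i\eta_i\,\delta_{z_i}
\]
in distribution for the weak topology. Conditionally on $h$, the pairs $(z_i,\eta_i)$ form a Poisson process on $\A\times(0,\infty)$ with intensity $C_\gamma\,\mu(\D z)\,\eta^{-1-2/\gamma}\D\eta$.
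\end{theorem}

After normalization to a probability measure, the limit has Poisson--Dirichlet weights with parameter $2/\gamma$. Its atoms are independent samples from the normalized critical chaos, whatever the value of $\gamma>2$.

\begin{remark}
We do not compute the constants $C_\gamma$. We do not treat $\beta\le1$, where Lemma \ref{lem:apriori}(b) is unavailable. We also do not treat the Hermitian process of \cite{Kel}, whose microscopic scale varies across the spectrum.
\end{remark}

\subsection{Organization and techniques}

We cut space-time into cells, each consisting of one gap during one microscopic unit of time. The proof follows the reductions
\[
\|e^{\Psi_N}\|_{L^\gamma(\text{cell }a)}\ \xrightarrow{\text{ coupling }}\ Y(a)\,e^{X_n(a)}\ \xrightarrow{\text{ first moments }}\ Y_j(a)\,e^{X_n(a)}\ \xrightarrow{\text{ Chen--Stein }}\ \text{Poisson limit}.
\]
Here $X_n$ is a log-correlated Gaussian field, $Y$ is a function of the noise that does not depend on $N$, and $Y_j$ is a strictly local approximation of $Y$.

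Section \ref{sec:lin} proves a priori bounds and linearizes the dynamics on mesoscopic scales. It uses characteristic curves, as in \cite{HL,Bou,BF,Kel}. Section \ref{sec:coupling} compares two systems of different sizes whose noises nearly agree in a window, and constructs $Y$. The difference of two coupled Dyson dynamics solves a discrete parabolic equation; this idea comes from work on universality \cite{EY,BEYY}. We analyze the equation by one truncated energy estimate in the manner of De Giorgi. Section \ref{sec:extremes} proves a limit theorem for the maximum of $Ye^{X_n}$, following the barrier method of \cite{Aid,BDZ,Mad}. Section \ref{sec:main} assembles the proofs. A Brownian estimate is left to the Appendix.

A coupling with the free field was used in \cite{BH} to study the maximum of the sine-Gordon field, where the remainder is continuous on the macroscopic scale. Three features of our setting require other arguments.
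\begin{enumerate}
\item[(i)] The factor $Y$ fluctuates on the microscopic scale, is unbounded, and depends on $X_n$. We approximate it at a polynomial rate in every $L^q$, which is strong enough to survive at extremal points.
\item[(ii)] The coefficients of the parabolic equation blow up at near collisions. They enter our estimate only through a time integral, which an exact identity controls.
\item[(iii)] The real part is a nonlocal function of the particles. The nonlocal contribution is absorbed by the Gaussian field, and only an almost local ratio enters $Y$.
\end{enumerate}

\subsection{Notations}

Constants $c,C>0$ may change from line to line and may depend on $\beta,\gamma$ and the set $\A$. Subscripts indicate further dependence. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-A})$ for every $A$. We write $M=(\log N)^3$, $Q_r=[-r,r]^2$, and $P_y(x)=\frac{y}{\pi(x^2+y^2)}$. The norm $\|\cdot\|_q$ is taken in $L^q(\Prob)$ for random variables and in $L^q(\D z)$ for deterministic functions.

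Several processes below have increments bounded in every $L^q$ by a power of $N$ times $|z-z'|^{1/2}$. For these, a pointwise bound that holds w.o.p.\ also holds w.o.p.\ uniformly on sets of polynomial size, by a grid and Kolmogorov's criterion. We use this without further comment.

\section{Rigidity and linearization}\label{sec:lin}

We pass to the microscopic variables $(x,t)=\frac N{2\pi}(\theta,\tau)$ and extend the ordered labels by $x_{k+N}=x_k+N$. Then \eqref{eq:DBM} reads
\begin{equation}\label{eq:micro}
\D x_k=\sigma\,\D B_k+b_k\,\D t,\qquad b_k=\frac1\pi\sum_{j\in\Z\setminus\{k\}}\frac1{x_k-x_j},\qquad \sigma^2=\frac2{\pi\beta},
\end{equation}
with the sum taken symmetrically about $k$. Write $x_k=k+v_k+\bar u$ with $\sum_{k=1}^Nv_k=0$, and choose the labels so that $\bar u(0)\in[0,1)$. Then $\bar u(0)$ is uniform and independent of $v$, and the law of $v$ is invariant under $k\mapsto k+1$. Since $\sum_{k=1}^Nb_k=0$, we have $\D\bar u=\sigma\D\bar B$, where $\bar B=\frac1N\sum_{k=1}^NB_k$. The process $v$ is an autonomous reversible diffusion.

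An \emph{$N$-system} is the stationary process $(v(t))_{t\in\R}$ together with a white noise $W$ on $(\R/N\Z)\times\R$ that drives it. This means that $\D B_k(t)=W([k,k+1)\times\D t)$, $B_k(0)=0$, and $v(t)$ is independent of the noise after time $t$. Kolmogorov's extension theorem gives such a pair. Its law is unique and invariant under the shifts of $\Z\times\R$. Unless stated otherwise we set $x_k=k+v_k$, which only rotates the configuration.

For $\Im w\ge0$ define
\[
\phi(w)=\log(1-e^{2\pi\ii w/N}),\qquad L_t(w)=\sum_{k=1}^N\phi(w-x_k(t)).
\]
Up to the rotation, $\Psi_N=\sqrt\beta\,\pp L$ on the real axis. We have
\[
\phi'(w)=\tfrac\pi N\big(\cot\tfrac{\pi w}N+\ii\big),\qquad \phi''(w)=-\sum_{l\in\Z}(w+lN)^{-2},\qquad -\Im\phi'(x+\ii y)=\pi\sum_{l\in\Z}P_y(x+lN)-\tfrac\pi N .
\]
Direct summation, and the product formula for the sine, give
\begin{align}
\Im L_t(x)&=\pi\big(v_k-\tfrac12+x-x_k\big)\qquad\text{for }x_k<x<x_{k+1},\label{eq:Im}\\
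\Re L_t(x+\ii y)-\Re L_t(x+\ii y')&=\pi(y'-y)+\frac12\sum_{j\in\Z}\log\frac{(x-x_j)^2+y^2}{(x-x_j)^2+y'^2}.\label{eq:Re}
\end{align}
Since $e^{L_t}$ is bounded and analytic in the upper half-plane, subharmonicity gives, for $p>0$,
\begin{equation}\label{eq:subh}
e^{p\Re L_t(x+\ii)}\le\int_\R P_1(x-x')e^{p\Re L_t(x')}\D x'\le C\int_0^Ne^{p\Re L_t(x')}\D x' .
\end{equation}

\subsection{A priori bounds}

Let $\mathcal V(t)=\sum_{1\le j\ne k\le N}(\pi/N)^2\sin^{-2}(\pi(x_j-x_k)/N)$.

\begin{lemma}\label{lem:apriori}
\textnormal{(a)} For every $q>0$,
\[
\E\exp\Big(q\sup_{k,\,t\in[0,1]}|v_k(t)|\Big)+\E\exp\Big(q\sup_{x,\,t\in[0,1]}\Re L_t(x+\ii)\Big)\le C_qN^{C_q}.
\]
In particular, w.o.p.\ $|v_k(t)|\le M/2$ for all $k$ and all $|t|\le N^2$.

\textnormal{(b)} W.o.p.\ $\int_0^1\mathcal V\,\D t\le CN$.
\end{lemma}

\begin{proof}
(a) Let $L$ be the log-characteristic polynomial of the circular $\beta$-ensemble at a fixed point of the circle. The Morris integral \cite[Chapter 4]{For} states that, for $\Re(a+b)>-1$,
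\[
\E\, e^{aL+b\bar L}=\prod_{j=0}^{N-1}\frac{\Gamma(1+\beta j/2)\,\Gamma(1+\beta j/2+a+b)}{\Gamma(1+\beta j/2+a)\,\Gamma(1+\beta j/2+b)} .
\]
Each factor is $1+O_{a,b}(1/(j+1))$. Hence $\E e^{q\Re L}$ and $\E e^{\pm q\Im L}$ are at most $C_qN^{C_q}$. The function $\Im L_t$ has slope $\pi$ and downward jumps, so $\sup|\Im L_t|$ is within $\pi$ of its maximum over $N$ equally spaced points. With \eqref{eq:Im} and \eqref{eq:subh}, this proves (a) at a fixed time.

To move in time we use the forward-backward decomposition of \cite{LZ}. On $[0,\delta]$, write the equation for $v_k$ and for its time reversal, which has the same law. The drifts cancel on subtraction. Thus $v_k(t)-v_k(0)$ is half the sum of two Brownian increments, and $\delta^{-1/2}\sup_{t\le\delta}|v_k(t)-v_k(0)|$ has Gaussian tails, uniformly in $N$ and $\delta$. Since $|\phi'(x+\ii)|\le C$, the oscillation of $L_t(x+\ii)$ on $[0,\delta]$ is at most $CN\max_k\sup_{t\le\delta}|v_k(t)-v_k(0)|$. Take $\delta=N^{-2}$, apply Cauchy--Schwarz, and sum over $N^2$ intervals.

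(b) Let $\mathcal E=\sum_{j<k}\log|e^{2\pi\ii x_j/N}-e^{2\pi\ii x_k/N}|$. Then $b=\nabla\mathcal E/\pi$ and $\Delta\mathcal E=-\mathcal V$. Up to a constant factor, $e^{\mathcal E}$ is the determinant of plane waves with frequencies $\frac{2\pi}N(k-\frac{N+1}2)$. Therefore $|\nabla\mathcal E|^2=\mathcal V-E_0$, with $E_0=\pi^2(N^2-1)/(3N)$. It\^o's formula gives
\[
\frac{\beta-1}{\pi\beta}\int_0^1\mathcal V\,\D t=\mathcal E(1)-\mathcal E(0)+\frac{E_0}\pi-\mathcal M_1,\qquad\langle\mathcal M\rangle_1\le\sigma^2\int_0^1\mathcal V\,\D t ,
\]
for a local martingale $\mathcal M$. Hadamard's inequality gives $\mathcal E\le\frac N2\log N$. The integral of $e^{\beta\mathcal E}$ against the uniform law is $\Gamma(1+\beta N/2)/\Gamma(1+\beta/2)^N\ge N^{\beta N/2}e^{-CN}$. Hence $\mathcal E(0)\ge\frac N2\log N-CN$ with probability at least $1-e^{-N}$. With the same probability, $-\mathcal M_1\le\eta\langle\mathcal M\rangle_1+N/(2\eta)$, by the exponential supermartingale. As $\beta>1$, a small fixed $\eta$ finishes the proof.
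\end{proof}

\subsection{Linearization along the characteristic curves}

The Gaussian counterpart of $\sqrt\beta L_t(w)$ is
\[
\mathfrak g(w,t)=-\sqrt{2/\pi}\int_{s<t}\phi'\big(w+\ii(t-s)-x'\big)\,W(\D x',\D s).
\]

\begin{lemma}\label{lem:lin}
Let $N^{1/20}\le\ell\le N$. W.o.p., for all $|x|,|t|\le N$ and $w=x+\ii\ell$, we have $|L_t'(w)|\le CM/\ell$ and
\[
\Big|\Im L_t(w)-\pi\sum_{j\in\Z}P_\ell(x-j)v_j(t)\Big|+\big|\sqrt\beta L_t(w)-\mathfrak g(w,t)\big|\le \frac{CM^2}\ell .
\]
\end{lemma}

\begin{proof}
The sum $\sum_{k=1}^N\phi(w-k)=\log(1-e^{2\pi\ii w})$ is exponentially small in $y=\Im w$. So if $|x_k-k|\le M$ for all $k$ and $y\ge\ell$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
L(w)=-\sum_{k=1}^N\phi'(w-k)(x_k-k)+O(M^2/y),\qquad |L'(w)|\le CM/y,\qquad |L''(w)|\le CM/y^2 .
\end{equation}
This proves the first two bounds.

For the last one, fix $(x,t)$ and put $t_0=t-N(\log N)^2$. Restore the center of mass, with $\bar u(t_0)=0$, so that \eqref{eq:micro} holds. W.o.p.\ $|x_k-k|\le M$ on $[t_0,t]$, and then restoring $\bar u$ changes $L_t(w)$ by $O(M^2/\ell)$. Apply It\^o's formula and symmetrize the drift with the identity $(\cot A-\cot B)\cot(B-A)=1+\cot A\cot B$. The result is
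\[
\D L_s=-\sigma\sum_{k=1}^N\phi'(\cdot-x_k)\,\D B_k+\Big(\ii L_s'-\frac{(L_s')^2}{2\pi}+\frac{2-\beta}{2\pi\beta}L_s''\Big)\D s .
\]
Evaluate this along $w_s=w+\ii(t-s)$, which removes the term $\ii L_s'$. By \eqref{eq:taylor}, the remaining drift has integral $O(M^2/\ell)$. The initial value $L_{t_0}(w_{t_0})$ is smaller than any power of $N$, and w.o.p.\ so is the contribution of $s<t_0$ to $\mathfrak g$.

In the martingale term, replace $x_k(s)$ by $x'$ for $x'\in[k,k+1)$. Stop when $\max_k|x_k-k|$ reaches $M$. The error is a martingale with quadratic variation at most $CM^2\int_0^\infty(\ell+s)^{-3}\D s\le CM^2/\ell^2$, so it is at most $M^2/\ell$ w.o.p. Since $\sigma\sqrt\beta=\sqrt{2/\pi}$, what remains is $\mathfrak g(w,t)/\sqrt\beta$.
\end{proof}

\section{Local coupling and quasi-locality}\label{sec:coupling}

Fix $\pp$ and $\gamma\in(2,\infty]$. Define the kernels and the complex Gaussian variable
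\[
\mathcal K^N(x,t)=-\sqrt{2/\pi}\,\phi'(x+\ii t)\one_{t>0},\qquad \mathcal K(x,t)=-\frac{\sqrt{2/\pi}}{x+\ii t}\one_{t>0},\qquad \Gamma=(\chi*\mathcal K^N*W)(0).
\]
The variance of $\Gamma$ is $O(\log N)$. The \emph{cell at the origin} is $\{(x,t):t\in[0,1],\ x_0(t)<x<x_1(t)\}$. We parametrize it by $(s,t)\in(0,1)\times[0,1]$, through $x=x_0+s\,d$ with $d=x_1-x_0$. Put
\begin{align*}
U&=\sqrt\beta\,\Im L_t(x)-\Im\Gamma, &\Pi&=1, &&\text{if }\pp=\Im,\\
U&=\sqrt\beta\,(\Re L_t(x+\ii)+\pi)-\Re\Gamma, &\Pi&=\prod_{j\in\Z}\frac{|x-x_j|}{\sqrt{1+(x-x_j)^2}}, &&\text{if }\pp=\Re .
\end{align*}
By \eqref{eq:Re}, in both cases $e^{\sqrt\beta\,\pp L_t(x)-\pp\Gamma}=e^U\Pi^{\sqrt\beta}$ and $0\le\Pi\le1$. The two variables of interest are
\begin{equation}\label{eq:YN}
Y^N=\big\|e^{\sqrt\beta\,\pp L-\pp\Gamma}\big\|_{L^\gamma(\mathrm{cell})}=\big\|e^U\Pi^{\sqrt\beta}d^{1/\gamma}\big\|_{L^\gamma(\D s\,\D t)},\qquad R^N=\inf_{t\in[0,1]}U(0+,t).
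\end{equation}
The second one serves only to show that the limiting constants are positive. For $a\in\Z^2$, we write $\Gamma(a)$, $Y^N(a)$, $R^N(a)$ for the same variables in the system shifted by $a$.

\subsection{Coupling of two systems}

We use the scales $\ell=N^{1/10}$, $D=N^{4/5}$ and $\nu=N^{9/10}$. Primes refer to a second system.

\begin{prop}\label{prop:coupling}
Let $N\le N'\le2N$, and let an $N$-system and an $N'$-system be defined on one probability space. Suppose that, for every $f\in L^2(Q_\nu)$, the variable $W(f)-W'(f)$ is centered Gaussian with standard deviation at most $N^{-3}\|f\|_2$. Then w.o.p.
\[
\sup_{s,t}\big(|U-U'|+|\Pi-\Pi'|+|d-d'|\big)\le N^{-1/25}.
\]
\end{prop}

\begin{proof}
All the bounds below hold w.o.p. Put $\varepsilon=MN^{-1/20}$.

\emph{Step 1: the Gaussian parts.} For $z=(x,t)\in Q_D$, let $\Delta(z)=\mathfrak g(x+\ii\ell,t)-\Gamma$. This is the integral of a deterministic kernel against $W(\D x',\D t')$. On the fundamental strip we have $|\phi'(w)|\le C/|w|$ and $|\phi''(w)|\le C/|w|^2$.

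Outside $Q_\nu$, the kernel is therefore $O(D/|z'|^2)$ if $|t'|>D+1$, and $O(1/|x'|)$ otherwise. Its $L^2$ norm there is $O((D/\nu)^{1/2})=O(N^{-1/20})$. Inside $Q_\nu$, replacing $\phi'(w)$ by $1/w$ changes the kernel by $O(1/N)$, hence by $O(\nu/N)$ in $L^2$. The resulting function $f_z\in L^2(Q_\nu)$ is the same for both systems, and $\|f_z\|_2\le C\log N$. The hypothesis gives
\begin{equation}\label{eq:gauss}
\sup_{Q_D}|\Delta-\Delta'|\le\varepsilon .
\end{equation}

\emph{Step 2: a parabolic equation.} Define
\[
w_k(t)=\big(\pi\sqrt\beta\,v_k(t)-\Im\Gamma\big)-\big(\pi\sqrt\beta\,v_k'(t)-\Im\Gamma'\big).
\]
For $|t|\le D$ we have $|w_k|\le CM$ for all $k$. Lemma \ref{lem:lin} and \eqref{eq:gauss} give
\begin{equation}\label{eq:avg}
\Big|\sum_{j\in\Z}P_\ell(k-j)w_j(t)\Big|\le C\varepsilon\qquad\text{for }|k|,|t|\le D .
\end{equation}
Let $\vartheta_k=\sqrt{2\pi}\,[(B_k-\bar B)-(B_k'-\bar B')]$. For $|k|,|j|,|t|\le D$, the hypothesis gives $|\vartheta_k-\vartheta_j|\le N^{-2}$. Since $\bar B(t)$ has variance $|t|/N$, we also have $|\vartheta_k|\le\varepsilon$. The function $w_k-\vartheta_k$ is differentiable, with derivative $\pi\sqrt\beta(b_k-b_k')$.

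In $b_k$, the terms with $|j-k|>\ell^2$ sum to $O(M/\ell^2)$, by comparison with $1/(k-j)$. The other terms contribute $\sum_jA_{kj}(w_j-w_k)$ to the derivative, where for $0<|k-j|\le\ell^2$
\[
A_{kj}=\frac1{\pi(x_k-x_j)(x_k'-x_j')}\ge\frac1{\pi(|k-j|+\ell)^2}\ge\frac{P_\ell(k-j)}{2\ell},
\]
and $A_{kj}=0$ otherwise. Subtract the right side from $A_{kj}$ on this range, and call the result $\tilde A_{kj}$. It is symmetric and $0\le\tilde A\le A$. The mass of $P_\ell$ beyond distance $\ell^2$ is $O(1/\ell)$, and $\sum_jP_\ell(j)=1+O(e^{-2\pi\ell})$. So \eqref{eq:avg} yields
\begin{equation}\label{eq:parab}
\partial_t(w_k-\vartheta_k)=\sum_j\tilde A_{kj}(w_j-w_k)-\frac{w_k}{2\ell}+O\Big(\frac\varepsilon\ell\Big),\qquad|k|,|t|\le D .
\end{equation}

\emph{Step 3: the energy estimate.} For a large constant $C_0$ and $|k|\le D$, let
\[
\zeta_k=\vartheta_k+C_0M|k|/D+C_0\varepsilon,\qquad e_k=(w_k-\zeta_k)_+ .
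\]
Then $e_k=0$ for $|k|>D/2$. Where $e_k>0$, the last two terms in \eqref{eq:parab} sum to at most $-e_k/(2\ell)$. Moreover,
\[
(e_k-e_j)(w_k-w_j)\ge(e_k-e_j)^2+(e_k-e_j)(\zeta_k-\zeta_j)\ge-\tfrac14(\zeta_k-\zeta_j)^2 .
\]
Multiply \eqref{eq:parab} by $2e_k$, sum over $k$ and symmetrize. Since $|\zeta_k-\zeta_j|\le CM|k-j|/D$,
\[
\partial_t\sum_ke_k^2\le-\frac1\ell\sum_ke_k^2+\frac{CM^2}{D^2}\sum_{|k|,|j|\le D}A_{kj}(k-j)^2 .
\]
In the last sum, each pair with $|k-j|\ge4M$ contributes $O(1)$, and there are $O(D\ell^2)$ nonzero terms. The other pairs contribute at most $CM^2(\mathcal V+\mathcal V')$ in total. Integrate over $[t-\ell M,t]$ and use Lemma \ref{lem:apriori}(b). For $|t|\le1$ this gives
\[
\sum_ke_k(t)^2\le CDM^2e^{-M}+CM^5\ell\Big(\frac{\ell^2}D+\frac N{D^2}\Big)\le CM^5N^{-1/2}.
\]
The same argument applies to $-w$. Consequently
\begin{equation}\label{eq:wsmall}
|w_k(t)|\le C\varepsilon\qquad\text{for }|k|\le N^{1/2},\ |t|\le1 .
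\end{equation}

\emph{Step 4: the observables.} The bound on $d-d'$ follows from \eqref{eq:wsmall}. With \eqref{eq:Im}, so does the case $\pp=\Im$.

Let $\pp=\Re$, and let $x,x'$ be the points with the same parameter $s$ in the two cells. The differences $x-x_j$ and $x'-x_j'$ agree within $C\varepsilon$ for $|j|\le N^{1/2}$, and within $CM$ for all $j$. Each factor of $\Pi$ lies in $[0,1]$ and has derivative at most $(1+(x-x_j)^2)^{-3/2}$. Hence $|\Pi-\Pi'|\le CM\varepsilon$.

The derivative of $y\mapsto\log\frac{y^2+1}{y^2+\ell^2}$ is at most $C\min\{(1+|y|)^{-1},\ell^2|y|^{-3}\}$. By \eqref{eq:Re}, the quantity $\Re L_t(x+\ii)-\Re L_t(x+\ii\ell)$ differs between the two systems by at most $CM\varepsilon+CM\ell^2/N$. Finally $|x|\le CM$, so Lemma \ref{lem:lin} gives $\sqrt\beta L_t(x+\ii\ell)-\Gamma=\Delta(0,t)+O(M^2/\ell)$. The same holds for the second system, and \eqref{eq:gauss} concludes the proof.
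\end{proof}

\subsection{Decomposition of the noise into scales}\label{subsec:scales}

Fix a smooth radial function $\rho\ge0$ on $\R^2$, supported in the disc of radius $1/2$, with $\int\rho^2=1$. Put $\rho_u=e^{-u}\rho(e^{-u}\cdot)$. Let $\WW$ be a white noise on $\R^2\times\R$, and define
\[
G_{i,j}(z)=\int_{\R^2\times(i,j]}\rho_u(z-y)\,\WW(\D y,\D u).
\]
We refer to $u$ as the \emph{layer}; it corresponds to the length $e^u$. The field $G_{i,j}$ has variance $j-i$ and range of dependence $e^j$. Since $\int|\hat\rho_u(k)|^2\D u=2\pi/|k|^2$, the field $G=G_{-\infty,\infty}$ is a whole-plane Gaussian free field, defined modulo constants.

Let $\mathcal H$ be the Hilbert transform in $x$. Set $\mathcal D=\partial_t+\mathcal H\partial_x$ if $\pp=\Im$, and $\mathcal D=\mathcal H\partial_t-\partial_x$ if $\pp=\Re$. The symbol of $\mathcal D$ has modulus $|k|$, so
\[
W=(2\pi)^{-1/2}\mathcal DG
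\]
is a white noise on $\R^2$. We have $\Im\mathcal K=\sqrt{2\pi}P_t(x)\one_{t>0}$ and $\Re\mathcal K=-\mathcal H\Im\mathcal K$. It follows that $(\pp\mathcal K)*W=G$ modulo constants.

Let $\mathcal N_j$ be the $\sigma$-field generated by $\WW$ on $\{|y|\le e^j,\ u\le j\}$. We call a function $Y$ of $\WW$ \emph{quasi-local} if there is $c>0$ such that, for every $q$, $Y\in L^q$ and
\[
\|Y-Y_j\|_q\le C_qe^{-cj},\qquad\text{where }Y_j=\E[Y\mid\mathcal N_j].
\]
It suffices to check this with any $\mathcal N_j$-measurable variable in place of $Y_j$. Sums and products of quasi-local variables are quasi-local. We write $Y(a)$ for $Y$ evaluated on the noise shifted by $a$.

\begin{lemma}\label{lem:local}
If $f\in L^2(Q_\nu)$ and $e^j\ge100\nu$, then $\|W(f)-\E[W(f)\mid\mathcal N_j]\|_2\le C(\nu e^{-j})^{1/4}\|f\|_2$.
\end{lemma}

\begin{proof}
The variable $W(f)$ is a linear combination of two integrals against $\WW$ of the form $(y,u)\mapsto(\partial\rho_u*\tilde f)(y)$. Here $\partial\in\{\partial_x,\partial_t\}$ and $\tilde f\in\{f,\mathcal Hf\}$. The map from $\tilde f$ to this kernel is bounded in $L^2$, by Plancherel's theorem.

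Let $r=(\nu e^j)^{1/2}$. The part of $\tilde f$ outside $Q_r$ has norm at most $C(\nu/r)^{1/2}\|f\|_2$. For the part inside $Q_r$, the layers $u\le j$ are $\mathcal N_j$-measurable. This part has $L^1$ norm at most $2r\|f\|_2$, and $\|\partial\rho_u\|_2\le Ce^{-u}$. So its layers $u>j$ contribute at most $Cre^{-j}\|f\|_2$.
\end{proof}

\begin{prop}\label{prop:ql}
There are quasi-local variables $Y\ge0$ and $R$, and $c>0$, with the following property. For every $N$-system whose noise coincides with $W$ on $Q_\nu$, and every $q$,
\[
\|Y^N-Y\|_q+\|R^N-R\|_q\le C_qN^{-c}.
\]
\end{prop}

\begin{proof}
For each $N$, sample an $N$-system whose noise is the restriction of $W$ to $\{|x|<N/2\}$. Proposition \ref{prop:coupling} applies to any two of these with $N\le N'\le2N$. By Lemma \ref{lem:apriori}(a), $\|\sup e^U\|_q\le C_qN^{C_q}$ for every $q$. Using this on the exceptional event, we get
\[
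\|\sup e^{U'}\|_q\le e^{N^{-1/25}}\|\sup e^U\|_q+C_qN^{-1}.
\]
Iterating over dyadic scales shows that $\|\sup e^U\|_q$ is bounded uniformly in $N$.

The map $\Pi\mapsto\Pi^{\sqrt\beta}$ is Lipschitz on $[0,1]$, the map $d\mapsto d^{1/\gamma}$ is H\"older, and $d\le CM$ w.o.p. So \eqref{eq:YN} shows that, under the hypotheses of Proposition \ref{prop:coupling},
\begin{equation}\label{eq:cauchy}
\|Y^N-Y^{N'}\|_q+\|R^N-R^{N'}\|_q\le C_qN^{-c}.
\end{equation}
On the exceptional event we used that all moments of $Y^N$ and $R^N$ are polynomial in $N$. For $R^N$ this follows from $|L_t(x+\ii)|\le CN\log N$ and Lemma \ref{lem:apriori}(a). Thus $Y^N$ and $R^N$ converge in every $L^q$, at rate $N^{-c}$, to limits $Y$ and $R$. The bound for any other $N$-system as in the statement follows from \eqref{eq:cauchy} with $N'=N$.

Given a large $j$, take $N=\lfloor e^{j/20}\rfloor$. Sample a second copy of $\WW$ and of the $N$-system, conditionally independently given $\mathcal N_j$. By Lemma \ref{lem:local}, the two systems satisfy the hypothesis of Proposition \ref{prop:coupling}. Jensen's inequality and \eqref{eq:cauchy} then give $\|Y^N-\E[Y^N\mid\mathcal N_j]\|_q\le C_qN^{-c}$. Hence $Y$ is a function of $\WW$ and is quasi-local. The same argument applies to $R$.
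\end{proof}

\section{Extremes of quasi-local perturbations}\label{sec:extremes}

The law of $\WW$ is invariant under the dilations $(y,u)\mapsto(e^ny,u+n)$. Fix one copy, the \emph{macroscopic noise}, and let $X_t$ be its field $G_{-t,0}$ and $X=X_\infty$. For each real $n$, the noise of Section \ref{subsec:scales} is taken to be the dilate of this copy. A site $a\in\Z^2$ then corresponds to $z_a=e^{-n}a$, and $X_t(z_a)=G_{n-t,n}(a)$. For fixed $z$, the process $t\mapsto X_t(z)$ is a standard Brownian motion. Put $\mm_t=2t-\frac34\log t$.

We use the following known facts about this Gaussian field.
\begin{enumerate}
\item[(G1)] For a unit square $Q$, $t\ge1$ and $y\ge0$, $\Prob(\max_QX_t>\mm_t+y)\le Ce^{-cy}$ \cite{Aco}.
\item[(G2)] For a fixed square $Q$, the variables $\max_{z_a\in Q}X_n(z_a)-\mm_n$ are tight \cite{DRZ}.
\item[(G3)] Almost surely, $e^{2X_t-2t}\D z\to0$ and $(2t-X_t)e^{2X_t-2t}\D z\to Z$ weakly, where the measure $Z$ charges every open set \cite{DRSV}. Moreover, $\sqrt{\log(1/\varepsilon)}\,\varepsilon^2e^{2X*\chi_\varepsilon}\D z$ converges in probability to a positive constant times $Z$ \cite{JSW,Lac}.
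\end{enumerate}
By stationarity and Fubini's theorem, a fixed Lebesgue-null set is almost surely $Z$-null.

Let $(\Xi_a)_{a\in\Z^2}$ be i.i.d.\ and independent of the noise, with $\E e^{\gamma'\Xi_0}<\infty$ for some $\gamma'>2$. For a regular set $\A\subset\R^2$ and a continuous function $F$ on it, define
\[
\MM_n(Y)=\max_{z_a\in\A}\ Y(a)\exp\big(X_n(z_a)+F(z_a)+\Xi_a-\mm_n\big).
\]

\begin{theorem}\label{thm:abs}
Let $Y\ge0$ be quasi-local. There is $c_Y\in[0,\infty)$, not depending on $\A$ or $F$, such that
\[
\lim_{n\to\infty}\Prob(\MM_n(Y)\le1)=\E\exp\Big(-c_Y\int_\A e^{2F}\D Z\Big).
\]
Here $F$ may be a random continuous function determined by the macroscopic noise.
\end{theorem}

\subsection{First moment estimates}

Let $F$ be deterministic and let $\kappa\ge\max(1,2\sup|F|)$. Sums over $a$ run over the $O(e^{2n})$ sites with $z_a\in\A$. Define
\[
\lambda=\mm_n/n,\qquad g(t)=\min(t,n-t)^{1/10},\qquad S_t(a)=\lambda t-X_t(z_a)-F(z_a).
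\]
We take $n$ large, so that $\frac32\le\lambda\le2$. Since $\frac tn\log n\le\log t+C$ for $1\le t\le n$,
\begin{equation}\label{eq:lambda}
\mm_t\le\lambda t+C,\qquad e^{(2-\lambda^2/2)t}\le Ct^{3/2}\qquad(1\le t\le n).
\end{equation}
Let $\mathcal C_a^i$ be the event that $S_t(a)\ge-\kappa-g(t)$ for all $t\in[0,n-i]$. Let $\mathcal G$ be the intersection of the events $\mathcal C_a^0$ over all sites.

The field $X_t$ has independent symmetric increments in $t$. Hence $\Prob(\sup_{s\le t}\max_QX_s>y)\le2\Prob(\max_QX_t>y)$ for $y>0$. Apply (G1) and \eqref{eq:lambda} at the right endpoint of each unit time interval, and sum. This gives
\begin{equation}\label{eq:good}
\Prob(\mathcal G^c)\le Ce^{-c\kappa}.
\end{equation}

The process $S(a)$ is a Brownian motion with drift $\lambda$. On $[0,T]$ its law has density $e^{\lambda(S_T-S_0)-\lambda^2T/2}$ with respect to the driftless law. Combine this with Lemma \ref{lem:ballot} and \eqref{eq:lambda}. For $0\le i\le n-1$ we obtain
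\begin{equation}\label{eq:density}
e^{2n}\,\Prob\big(\mathcal C_a^i,\ S_{n-i}(a)\in\D y\big)\le C_\kappa(1+i)e^{2i}(1+|y|)e^{\lambda y}\,\D y .
\end{equation}

\begin{lemma}\label{lem:FM}
Let $q\ge10$, and let $V\ge0$ be a function of the noise. Suppose either that $1\le i\le n-1$ and $V$ depends only on the layers $u\le i$, or that $i=n$. Then
\[
e^{2n}\,\Prob\big(\mathcal C_a^i,\ Ve^{X_n(z_a)+F(z_a)+\Xi_a}>e^{\mm_n}\big)\le C_{\kappa,q}\,e^{6i/q}\,\|V+V^3\|_q .
\]
\end{lemma}

\begin{proof}
Let $i\le n-1$. The inequality in the event reads $S_{n-i}(a)<\Theta$, where $\Theta=\log V+\Xi_a+G_{0,i}(a)-\lambda i$. This variable is independent of $(S_t(a))_{t\le n-i}$. By \eqref{eq:density}, the left side is at most
\begin{equation}\label{eq:FM}
C_\kappa(1+i)e^{2i}\,\E\big[(1+|\Theta|)e^{\lambda\Theta}\big].
\end{equation}
We have $(1+|\log V|)V^\lambda\le C(V+V^3)$, and $\E[(1+|\Xi_a|)e^{\lambda\Xi_a}]\le C$. By \eqref{eq:lambda},
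\[
e^{2i}e^{\lambda(G_{0,i}-\lambda i)}\le Ci^{3/2}e^{\lambda G_{0,i}-\lambda^2i/2}.
\]
The last exponential has $L^{q/(q-2)}$ norm at most $e^{5i/q}$. H\"older's inequality with exponents $q,q,q/(q-2)$ bounds \eqref{eq:FM} as claimed. For $i=n$, use Markov's inequality with exponent $\lambda$ and the same H\"older estimate.
\end{proof}

We apply the lemma to the telescoping decomposition
\begin{equation}\label{eq:tele}
Y=Y_j+\sum_{i=j}^{n_0-1}(Y_{i+1}-Y_i)+(Y-Y_{n_0}),\qquad n_0=\lfloor n\rfloor-1 .
\end{equation}
Its last term is covered by the case $i=n$.

\begin{lemma}\label{lem:reduce}
\textnormal{(a)} If $Y\ge0$ is quasi-local, then $\MM_n(Y)$ is tight, and for every $\delta>0$,
\[
\lim_{j\to\infty}\limsup_{n\to\infty}\Prob\big(|\MM_n(Y)-\MM_n(Y_j)|>\delta\big)=0 .
\]
\textnormal{(b)} If $R$ is quasi-local, then $\max_{z_a\in\A}(X_n(z_a)+R(a))-\mm_n$ is bounded below in probability.
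\end{lemma}

\begin{proof}
(a) Let $c$ be the exponent in the definition of quasi-locality. Take $V=e^{ci/2}|Y_{i+1}-Y_i|(a)$ and $q\ge24/c$ in Lemma \ref{lem:FM}. This gives
\[
\Prob\big(\mathcal G,\ \MM_n(|Y_{i+1}-Y_i|)>e^{-ci/2}\big)\le C_\kappa e^{-ci/4}.
\]
The last term of \eqref{eq:tele} is treated in the same way. Sum over $i\ge j$, and then let $\kappa\to\infty$ using \eqref{eq:good}. This proves the limit. Lemma \ref{lem:FM} with $V=Y_j(a)/K$ shows that $\MM_n(Y_j)$ is tight for each $j$, so $\MM_n(Y)$ is tight.

(b) Take $F=0$ and $\Xi=0$. By (G2), with probability close to one when $K$ is large, some site has $X_n(z_a)>\mm_n-K$. Suppose that $R(a)<-K'$ there, and decompose $R$ by \eqref{eq:tele} with $j=1$. Then some term, of index $i$, exceeds $K'/(4i^2)$ in absolute value. The indicator of this event has $L^q$ norm at most $C_qi^2e^{-ci}/K'$. Apply Lemma \ref{lem:FM} with $V$ equal to $e^K$ times the indicator, and sum over $i$. The probability that such a site exists and $\mathcal G$ holds is at most $C_{\kappa,K}/K'$.
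\end{proof}

\subsection{Poisson approximation}

\begin{proof}[Proof of Theorem \ref{thm:abs}]
We prove that, for deterministic $F$ and every bounded function $\Upsilon$ of the macroscopic noise,
\begin{equation}\label{eq:stable}
\E\big[\Upsilon\,\one_{\MM_n(Y)\le1}\big]\longrightarrow\E\Big[\Upsilon\exp\Big(-c_Y\int_\A e^{2F}\D Z\Big)\Big]
\end{equation}
for some $c_Y\in[0,\infty]$. Tightness of $\MM_n(Y)$ then forces $c_Y<\infty$. A random $F$ is uniformly close, with high probability, to one of finitely many deterministic functions. So the random case follows from \eqref{eq:stable} and monotonicity in $F$.

Adding $\delta$ to $F$ changes the right side of \eqref{eq:stable} by $O(\delta)$, uniformly in the constant. By Lemma \ref{lem:reduce}(a), it therefore suffices to prove \eqref{eq:stable} for each $Y_j$. Any limit point of the constants $c_{Y_j}$ then serves as $c_Y$. We fix $j\ge1$ and allow all constants to depend on it.

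\emph{Step 1: repulsion from the barrier.} For $k\le n$ put
\[
\Theta_k(a)=\log Y_j(a)+\Xi_a+G_{0,k}(a)-\lambda k .
\]
Let $E_a$ be the event that the term of index $a$ in $\MM_n(Y_j)$ exceeds $1$. For every $k$ it equals $\{S_{n-k}(a)<\Theta_k(a)\}$. Take an integer $r\ge j+2$, and let
\[
\mathcal B_a=\mathcal C_a^j\cap\{S_t(a)\ge g(t)\text{ for all }t\in[r,n-r]\}.
\]
Below, $\epsilon_r$ denotes quantities that tend to zero as $r\to\infty$ with $\kappa$ fixed, uniformly in large $n$. By the second part of Lemma \ref{lem:ballot}, \eqref{eq:density} with $i=j$ gains a factor $\epsilon_r$ on $\mathcal C_a^j\setminus\mathcal B_a$. Hence
\begin{equation}\label{eq:repulsion}
\sum_a\Prob(E_a\cap\mathcal C_a^j)\le C_\kappa,\qquad\sum_a\Prob(E_a\cap\mathcal C_a^j\setminus\mathcal B_a)\le\epsilon_r .
\end{equation}
Order the sites lexicographically. Let $I_a$ be the indicator that $E_a\cap\mathcal B_a$ occurs and that $E_b$ fails for all earlier sites $b$ with $|b-a|\le e^r$. Outside an event of probability $Ce^{-c\kappa}+\epsilon_r$, the event $E_a$ implies $\mathcal B_a$ at every site. In that case, considering the first site at which $E_a$ occurs shows that
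\begin{equation}\label{eq:declump}
\MM_n(Y_j)\le1\iff\sum_aI_a=0 .
\end{equation}

\emph{Step 2: pairs.} Let $k\in[r,n-r]$, and condition on the layers $u>k$. The event $\mathcal B_b$ requires $x=S_{n-k}(b)\ge g(n-k)$. It also requires $S(b)\ge-\kappa-r$ on $[n-k,n-j]$. Remove the drift and use the bound \eqref{eq:killed} for a flat barrier. The conditional probability of $E_b\cap\mathcal B_b$ is then at most
\begin{equation}\label{eq:pair}
Ce^{-\lambda^2(k-j)/2}\,\frac{(x+\kappa+r)e^{-\lambda x}}{(k-j)^{3/2}}\ \E\int_{-\infty}^{\Theta_j(b)}(|y|+\kappa+r)e^{\lambda y}\D y\ \le\ C_\kappa r^2e^{-2k}e^{-g(n-k)},
\end{equation}
where we used \eqref{eq:lambda}. If $|a-b|>e^k$, the events $E_a\cap\mathcal B_a$ and $E_b\cap\mathcal B_b$ are independent under this conditioning.

Let $\mathcal F_r$ be generated by the layers $u>n-r$, and put $p_a=\E[I_a\mid\mathcal F_r]$. The $\sigma$-field $\mathcal F_r$ is a fixed sub-$\sigma$-field of the macroscopic noise. Given $\mathcal F_r$, the variable $I_a$ is independent of the family of all $I_b$ with $|b-a|>3e^{n-r}$. The Chen--Stein bound \cite[Theorem 1]{AGG} states that
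\[
\Big|\Prob\Big(\sum_aI_a=0\Bigm|\mathcal F_r\Big)-e^{-\sum_ap_a}\Big|\le\sum_{|a-b|\le3e^{n-r}}\big(p_ap_b+\one_{a\ne b}\E[I_aI_b\mid\mathcal F_r]\big).
\]
For the first term, apply \eqref{eq:pair} with $k=n-r$. For the second, note that $I_aI_b=0$ when $0<|a-b|\le e^r$. For the other pairs, apply \eqref{eq:pair} with the largest integer $k\le n-r$ such that $e^k<|a-b|$. For each $a$, there are $O(e^{2k})$ sites $b$ with a given $k$. By \eqref{eq:repulsion}, the right side has expectation at most
\begin{equation}\label{eq:CS}
C_\kappa r^2\sum_{k\ge r}e^{-k^{1/10}}\le\epsilon_r .
\end{equation}

\emph{Step 3: simplifying the indicators.} Take an integer $r'\ge r$. Define $I_a'$ by making two changes in $I_a$.
\begin{enumerate}
\item[(1)] Replace $\mathcal B_a$ by $\mathcal C_a^j\cap\{S_t(a)\ge0\text{ for all }t\in[r,n-r']\}$.
\item[(2)] For each neighbor $b$, replace $E_b$ by $\{S_{n-r'}(a)<\Theta_{r'}(b)\}$. Use all earlier $b\in\Z^2$ within distance $e^r$, whether or not $z_b\in\A$.
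\end{enumerate}
We bound $\sum_a\E|I_a-I_a'|$. The first change costs at most $\epsilon_r$, by \eqref{eq:repulsion}. The sites within distance $e^r$ of the boundary form a vanishing proportion, so they cost $o(1)$ as $n\to\infty$.

For the other sites, put $\delta=e^{-r'/2}$. The second change matters only if $E_a\cap\mathcal C_a^j$ occurs and, for one of the $O(e^{2r})$ neighbors $b$,
\[
|S_{n-r'}(a)-S_{n-r'}(b)|>\delta\qquad\text{or}\qquad|S_{n-r'}(a)-\Theta_{r'}(b)|\le\delta .
\]
In the first case, since $F(z_a)-F(z_b)=o(1)$, there is an integer $i\ge r'$ for which $|G_{i,i+1}(a)-G_{i,i+1}(b)|>e^{-i/2}/10$; the top layer is truncated at $n$. This increment is Gaussian with standard deviation at most $Ce^{r-i}$, so the event has probability at most $2\exp(-ce^{i-2r})$. Apply Lemma \ref{lem:FM} with $V$ equal to $Y_j(a)$ times its indicator, and sum over $i\ge r'$. The result tends to zero as $r'\to\infty$.

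In the second case, integrate \eqref{eq:density} with $i=r'$ over an interval of length at most $2\delta$ lying below $\Theta_{r'}(a)$. The function $(1+|y|)e^{\lambda y}$ is increasing. So we get $2\delta$ times \eqref{eq:FM}, which is at most $C_\kappa\delta e^{r'/4}$ when $q=24$. Altogether,
\begin{equation}\label{eq:Iprime}
\limsup_{r'\to\infty}\ \limsup_{n\to\infty}\ \sum_a\E|I_a-I_a'|\le\epsilon_r .
\end{equation}

\emph{Step 4: the intensity.} The variable $I_a'$ is a product of three indicators. The first is the barrier condition on $[0,r]$, which is $\mathcal F_r$-measurable and holds on $\mathcal G$. The second is positivity of $S(a)$ on $[r,n-r']$. The third depends only on $y=S_{n-r'}(a)$, on the layers $u\le r'$ and on $\Xi$. Let $J_n(y)$ be its conditional expectation given $y$.

The function $J_n$ does not depend on $a$, $\A$ or $F$, and it depends on $n$ only through $\lambda$. It is at most $\Prob(\Theta_{r'}(0)>y)\le C_{r'}e^{-\gamma'y}$. For fixed noise and $\Xi$, the third indicator converges as $\lambda\to2$ for all but finitely many $y$. So $J_n$ converges almost everywhere to a function $J$.

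Put $T=n-r-r'$ and $x=S_r(a)$. Let $p_T$ be the heat kernel killed at $0$, extended by zero for $x\le0$. When the first indicator equals one,
\[
e^{2n}\,\E[I_a'\mid\mathcal F_r]=e^{2n-\lambda^2T/2}e^{-\lambda x}\int_0^\infty p_T(x,y)e^{\lambda y}J_n(y)\,\D y .
\]
As $n\to\infty$, we have $e^{2n-\lambda^2T/2}T^{-3/2}\to e^{2r+2r'}$. Also $T^{3/2}p_T(x,y)\to\sqrt{2/\pi}\,x_+y$, with the domination \eqref{eq:killed}. So the right side converges, locally uniformly in $x$, to
\[
c_*\,x_+e^{2r-2x},\qquad c_*=c_*(\kappa,r,r')=\sqrt{2/\pi}\,e^{2r'}\int_0^\infty ye^{2y}J(y)\,\D y .
\]
Sum over $a$ as a Riemann sum. On $\mathcal G$ we obtain $\sum_a\E[I_a'\mid\mathcal F_r]=c_*Z_r+o(1)$, where
\[
Z_r=\int_\A(2r-X_r-F)_+\,e^{2X_r-2r}e^{2F}\,\D z .
\]

\emph{Step 5: conclusion.} Choose $r=r(\kappa)\to\infty$ and then $r'=r'(\kappa)$ so large that the errors in \eqref{eq:repulsion}, \eqref{eq:CS} and \eqref{eq:Iprime} vanish as $\kappa\to\infty$. These errors depend on $\A$ only through a constant factor, and on $F$ only through $\kappa$. So one choice works for all $\A$ and $F$. With \eqref{eq:good} and \eqref{eq:declump},
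\[
\lim_{\kappa\to\infty}\limsup_{n\to\infty}\ \E\big|\Prob(\MM_n(Y_j)\le1\mid\mathcal F_r)-e^{-c_*Z_r}\big|=0 .
\]
By (G1), $\max_\A X_r-2r\to-\infty$ in probability. By (G3), $Z_r$ therefore converges in probability to $\int_\A e^{2F}\D Z$, which is positive and finite. Let $c_{Y_j}\in[0,\infty]$ be a limit point of $c_*$ as $\kappa\to\infty$. We obtain \eqref{eq:stable} whenever $\Upsilon$ is measurable for some $\mathcal F_r$, and then for all bounded $\Upsilon$ by approximation in $L^1$.
\end{proof}

\section{Proofs of main theorems}\label{sec:main}

Take $n=\log(N/2\pi)$, so that $z_a=2\pi a/N$ and $\mm_n=m_N-2\log(2\pi)+o(1)$. We cut the cylinder along $\theta=\pi$ and identify the rest with the strip $\Sigma=(-\pi,\pi)\times\R$. For every $N$, we realize the $N$-system with noise equal to the microscopic planar noise $W$ on $\{|x|<N/2\}$. In macroscopic units, the field $\pp\mathcal K^N*W$ does not depend on $N$. It is the convolution of the noise on the cylinder with
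\[
\pp\Big(\ii\sqrt{2/\pi}\sum_{l\ge1}e^{\ii l\theta-l\tau}\Big)\one_{\tau>0}.
\]
Its covariance is $\sum_{l\ge1}l^{-1}e^{-l|\tau-\tau'|}\cos l(\theta-\theta')$, so we may call it $h$. Then $\pp\Gamma(a)=(h*\chi_{e^{-n}})(z_a)$.

\subsection{The Gaussian part}

\begin{lemma}\label{lem:gaussian}
The field $F_0=h-X$ is a continuous function on $\Sigma$, and there $\mu$ is a positive constant times $e^{2F_0}Z$. There is a Gaussian variable $R_0$, with $R_0$ and $e^{R_0}$ quasi-local, such that in probability, uniformly for $z_a$ in compact subsets of $\Sigma$,
\[
\pp\Gamma(a)-X_n(z_a)-R_0(a)-F_0(z_a)\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
We work in macroscopic units, in which $\phi(w)=\log(1-e^{\ii w})$. Modulo constants, $G=\pp\mathcal K*W$. The field $G-X$, made of the layers $u>0$, is smooth.

Consider $h-G$ at a point $z$ in a compact subset of $\Sigma$. Against the noise inside $\Sigma$, its kernel is built from $\phi'(w)-1/w$, which is bounded with derivative $O((1+|w|)^{-2})$ on the relevant range. Against the noise outside $\Sigma$, it is built from $1/w$ with $|w|$ bounded below. Both kernels carry the cutoff $\one_{\tau>0}$. Hence the increments of $h-G$ have variance at most $C|z-z'|$, and $F_0$ is continuous. The statement about $\mu$ follows from (G3).

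In microscopic units, define
\[
R_0^{(j)}=(G_{-\infty,0}*\chi)(0)+(G_{0,j}*\chi-G_{0,j})(0).
\]
For $j\ge1$ this variable is $\mathcal N_j$-measurable. It converges as $j\to\infty$ to a Gaussian variable $R_0$, with $\|R_0-R_0^{(j)}\|_2\le Ce^{-j}$. So $R_0$ and $e^{R_0}$ are quasi-local. Finally,
\[
\pp\Gamma(a)=X_n(z_a)+R_0^{(n)}(a)+(F_0*\chi_{e^{-n}})(z_a),
\]
and a union bound over the sites concludes.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:max} and \ref{thm:freeze}, and of Corollary \ref{cor:rig}}

We treat the two theorems together. Let $\gamma\in(2,\infty]$. If $\gamma<\infty$, let $\Xi$ and the $\Xi_a$ be independent with distribution function $\exp(-e^{-\gamma y})$. If $\gamma=\infty$, let them be zero. For nonnegative numbers $y_a$,
\begin{equation}\label{eq:maxstable}
\max_a\,y_ae^{\Xi_a}\ \overset{d}=\ \|(y_a)\|_{\ell^\gamma}\,e^{\Xi}.
\end{equation}
Let $\mathfrak N(\A,f)$ be the norm of $e^{\Psi_N+f-\mm_n}$ in $L^\gamma(\A,e^{2n}\D z)$. We show that, for a constant $c_\gamma\in(0,\infty)$,
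\begin{equation}\label{eq:main}
\Prob\big(\mathfrak N(\A,f)\,e^{\Xi}\le1\big)\longrightarrow\E\exp\Big(-c_\gamma\int_\A e^{2f}\D\mu\Big).
\end{equation}
By stationarity, we may assume that $\A$ lies at positive times.

\emph{Sets inside the strip.} Let $\A\subset\Sigma$, and extend $f$ continuously. The cells tile the cylinder up to their boundaries. By Lemma \ref{lem:apriori}(a), and since $|\bar u|\le M$ w.o.p.\ at bounded macroscopic times, the cell of index $a$ lies within macroscopic distance $O(M/N)$ of $z_a$. The norm of $e^{\Psi_N}$ on this cell is $Y^N(a)e^{\pp\Gamma(a)}$.

Take finite unions of squares $\A^-$ and $\A^+$ that approximate $\A$ strictly from inside and from outside. With probability tending to one, $\mathfrak N(\A,f)$ lies between the $\ell^\gamma$ norms over $z_a\in\A^-$ and over $z_a\in\A^+$ of
\[
Y^N(a)\exp\big(X_n(z_a)+R_0(a)+F_0(z_a)+f(z_a)-\mm_n+o(1)\big).
\]
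Here we used Lemma \ref{lem:gaussian}. For these sites, the square $a+Q_\nu$ lies in the microscopic strip. So Proposition \ref{prop:ql} and a union bound give $\max_a|Y^N(a)-Y(a)|\le N^{-c/2}$ with probability tending to one.

Replacing $Y^N$ by $Y$ therefore changes each norm by at most $N^{-c/2}$ times the same norm without the factor $Y^N$. The latter is tight, by \eqref{eq:maxstable} and Lemma \ref{lem:reduce}(a) applied to $e^{R_0}$. Now apply \eqref{eq:maxstable} and Theorem \ref{thm:abs} to the quasi-local variable $Ye^{R_0}$, with $F=F_0+f$. Letting $\A^\pm$ approach $\A$, whose boundary is $\mu$-null, gives \eqref{eq:main} with some $c_\gamma\in[0,\infty)$.

\emph{General sets.} Let $\A_\eta$ be the $\eta$-neighborhood of the cut, restricted to a bounded time interval. By rotation invariance, \eqref{eq:main} applies to $\A_\eta$. Since $c_\gamma<\infty$ and $\mu(\A_\eta)\to0$, it shows that $\mathfrak N(\A_\eta,0)\to0$ in probability when $N\to\infty$ and then $\eta\to0$. Removing $\A_\eta$ proves \eqref{eq:main} for every regular set.

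\emph{Positivity of the constant.} Let $a=(k,l)$ and $t\in[l,l+1]$. If $\pp=\Re$, inequality \eqref{eq:subh} at $x=x_k(t)$ shows that the $L^\gamma$ norm of $e^{\sqrt\beta\,\pp L_t}$ over the whole circle is at least $c\,e^{\pp\Gamma(a)+R^N(a)}$. If $\pp=\Im$, the same bound holds because $\Im L_t\ge\pi(v_k-\frac12)$ on $[x_k-1,x_k)$, by \eqref{eq:Im}.

Take $\A=(\R/2\pi\Z)\times[0,3]$. By Proposition \ref{prop:ql} and Lemma \ref{lem:gaussian},
\[
\log\mathfrak N(\A,0)\ge\max_{z_a\in[0,1]\times[1,2]}\big(X_n(z_a)+(R+R_0)(a)\big)-\mm_n-O_{\Prob}(1).
\]
By Lemma \ref{lem:reduce}(b), the right side is bounded below in probability. If $c_\gamma$ were zero, \eqref{eq:main} with large constant $f$ would give $\mathfrak N(\A,0)\to0$ in probability. Hence $c_\gamma>0$.

\begin{proof}[Proof of Theorem \ref{thm:max}]
This is \eqref{eq:main} with $\gamma=\infty$. The difference $m_N-\mm_n$ converges and is absorbed in the constant.
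\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:freeze}]
For $\gamma<\infty$, the left side of \eqref{eq:main} equals $\E\exp(-\mathfrak N(\A,f)^\gamma)$. So for every positive continuous function $\psi$ on $\A$,
\[
\E\exp\Big(-\int_\A\psi\,N^2e^{\gamma(\Psi_N-m_N)}\D z\Big)\longrightarrow\E\exp\Big(-c_\gamma'\int_\A\psi^{2/\gamma}\D\mu\Big),
\]
with $c_\gamma'\in(0,\infty)$. The integral $\int_0^\infty(1-e^{-\psi\eta})\eta^{-1-2/\gamma}\D\eta$ is a finite constant times $\psi^{2/\gamma}$. Hence the limit is the Laplace functional of the measure in the statement. On a compact set, convergence of these functionals implies convergence in distribution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rig}]
We have $N(\theta_k-\bar\theta_k)=2\pi v_k$. By \eqref{eq:Im}, $\sup_x\Im L_t(x)=\pi(\max_kv_k(t)+\frac12)$. So the maximum in the corollary equals $\frac2{\sqrt\beta}\sup_\A\Psi_N-\pi$, and Theorem \ref{thm:max} applies.
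\end{proof}

\appendix
\section{A Brownian barrier estimate}

By the reflection principle, the heat kernel killed at $0$ satisfies, for $x,y\ge0$,
\begin{equation}\label{eq:killed}
p_T(x,y)=\frac{e^{-(x-y)^2/2T}}{\sqrt{2\pi T}}\big(1-e^{-2xy/T}\big)\le\sqrt{2/\pi}\;xy\,T^{-3/2}.
\end{equation}
The following curved version is of a classical type, see for example \cite{BDZ}. We prove the form that we need.

\begin{lemma}\label{lem:ballot}
Let $g(t)=\min(t,n-t)^{1/10}$, $\kappa\ge1$, $0\le i\le n-1$ and $T=n-i$. Let $B$ be a standard Brownian motion with $|B_0|\le\kappa$. On the event that $B_t\ge-\kappa-g(t)$ for all $t\le T$, the variable $B_T$ has density at most $C_\kappa(1+i)(1+|y|)T^{-3/2}$.

If we also require that $B_t<g(t)$ for some $t\in[r,n-r]$, this bound gains a factor $\epsilon_r$. For fixed $\kappa$ and $i$, we have $\epsilon_r\to0$ as $r\to\infty$, uniformly in $n\ge2r$.
\end{lemma}

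\begin{proof}
Put $T'=T-1$. It suffices to prove the same bounds for the probability that $B_{T'}\in[y,y+1]$, and then to run the last unit of time freely. For an integer $k\in[0,T']$, let $k_*=1+\min(k,T'-k)$ and $I_k=[k,k+1]\cap[0,T']$. We claim that for $u\in\R$ and $v\ge0$,
\begin{equation}\label{eq:visit}
\Prob\Big(\min_{[0,T']}B\ge-u,\ \min_{I_k}B\le-u+v,\ B_{T'}\in[y,y+1]\Big)\le C_\kappa\frac{(1+|u|)^2(1+v)^3(1+|y|)}{T^{3/2}k_*^{3/2}} .
\end{equation}
By \eqref{eq:killed}, a Brownian motion from $x\ge0$ stays nonnegative for time $s\ge0$ and ends in $[z,z+1]$ with probability at most $C(1+x)(1+z)(1+s)^{-3/2}$. Use this before and after $I_k$, and sum over the integer parts $z,z'$ of $B+u$ at the two ends of $I_k$. The visit below level $v$ has probability at most $Ce^{-c(z-v)_+^2}$, and $z'-z$ has Gaussian tails. So the sum of $(1+z)(1+z')$ against these probabilities is at most $C(1+v)^3$. This proves \eqref{eq:visit}.

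Decompose the barrier event according to an interval $I_k$ on which the minimum is attained, and an integer $u$ such that the minimum lies in $[-u,-u+1]$. The barrier forces $|u|\le\kappa+2+(k_*+i+2)^{1/10}$. Summing \eqref{eq:visit} with $v=1$ over $u$ and $k$ gives the first bound, since $\sum_kk_*^{3/10-3/2}\le C$.

For the second bound, fix a large $u_0$. The terms with $u>u_0$ occur only when $k_*$ is large, so their relative contribution tends to zero as $u_0\to\infty$. For the other paths, apply \eqref{eq:visit} with $u=u_0$ and $v=u_0+(k_*+i+2)^{1/10}$, and sum over the intervals $I_k$ that meet $[r,n-r]$. These have $k_*\ge r-i-2$. The sum is the tail of a convergent series, so it tends to zero as $r\to\infty$.
\end{proof}

\end{document}
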